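# Smoothness at almost every time for porous medium free boundaries up to dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimensions $n\le4$ the free boundary of the porous medium equation, outside the initial support, is a smooth hypersurface at almost every time. This holds for every exponent $m>1$ and every non-negative integrable datum. In higher dimensions, the singular set at almost every time has zero $\mathcal H^{n-4}$ measure. The proof does not classify blow-ups. It combines the Krylov–Safonov inequality for a linearized equation, a barrier for the region of low pressure, and an endpoint estimate of Morse–Sard type.

## 1. Introduction

Let $n\ge2$ and $m>1$. We study the Cauchy problem

$$\partial_tu=\Delta u^m\ \text{ in }\mathbb R^n\times(0,\infty),\qquad u(\cdot,0)=u_0,\tag{1.1}$$

where $u_0\in L^1(\mathbb R^n)$ is non-negative and not identically zero. The gas invades the initially empty region $\Omega:=\mathbb R^n\setminus\operatorname{spt}u_0$. Over $\Omega$, the free boundary is the graph of the *arrival time*

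$$T(x):=\inf\{t>0:u(x,t)>0\}.$$

We call $x\in\Omega$ *regular* if $T$ is $C^\infty$ near $x$ with $DT\neq0$, and the pressure $u^{m-1}$ is $C^\infty$ up to the free boundary near $(x,T(x))$ with non-zero gradient. The other points of $\Omega$ form the *singular set* $\Sigma$, and $T(\Sigma)$ is the set of *singular times*.

Singular points arise in two ways. Fronts can collide, as in the solution $u^{m-1}=\frac{m-1}{m}(|x_1|+t)_+$, $t\le0$. Holes can also close with infinite speed, as in the focusing solutions of Aronson and Graveleau [3]. We ask whether such events can occupy a set of times of positive measure.

**Theorem 1.1.** *Let $u$ solve (1.1). If $n\le4$, then for almost every $t>0$ the set $\partial\{u(\cdot,t)>0\}\cap\Omega$ is a $C^\infty$ hypersurface and the pressure is $C^\infty$ up to it. If $n\ge5$, then $\mathcal H^{n-4}(\Sigma\cap\{T=t\})=0$ for almost every $t>0$.*

When there is no waiting time, the whole free boundary lies over $\Omega$.

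For general data, Caffarelli and Friedman [6] proved that the free boundary is Hölder continuous. For non-degenerate data and large times, it is Lipschitz by Caffarelli, Vázquez and Wolanski [7], $C^{1,\alpha}$ by Caffarelli and Wolanski [8], and smooth by Koch [17]. Smoothness for short times is due to Daskalopoulos and Hamilton [11] and to Koch. Kienzler, Koch and Vázquez [16] showed that flat solutions are smooth, and conjectured that monotonicity in a cone of directions is enough. Liu, Wang and Zhou [19] recently proved this conjecture, and also constructed a solution with infinitely many singular times. These smoothness theorems concern situations in which singularities are excluded. We know of no published result on smoothness at almost every time for general data in any dimension $n\ge2$.

More is known for the one-phase Stefan problem. Building on the work of Caffarelli [4], Figalli, Ros-Oton and Serra [15] proved smoothness at almost every time for $n\le3$. Colombo [10] reached $n=4$, and a recent preprint of Long [20] treats all dimensions. That theory starts from the fact that singular blow-ups are quadratic polynomials. For (1.1) the focusing exponents are not explicit, and Angenent and Aronson [1] found infinitely many symmetry-breaking bifurcations from the radial profile. We therefore look for an argument that does not depend on the profiles.

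Our main object is the vector field $f=Dw/\partial_tw$, where $w=\int_0^tu^m$. Its components are quotients of solutions of one linear equation, whose diffusion coefficient is a multiple of the pressure. Where the pressure has its natural size, we use the Krylov–Safonov theory. Where it is small, information travels slowly and a barrier suffices. A splitting of this kind, between uniform parabolicity and a bound on propagation, was used by Chang-Lara and Santos [9] to prove Hölder estimates.

We borrow three further devices. The comparison of derivatives of $w$ with $\partial_tw$ comes from the Stefan problem [5, 15]. So does the treatment of a collision as two separate smooth fronts [15]. Our boundary Harnack arguments use almost-positivity in the manner of De Silva and Savin [12].

Dimension four is an endpoint. On $\Sigma$ the arrival time satisfies $|T(x)-T(y)|\le C|x-y|^2$, and the singular points that are not collisions have dimension at most $n-2$. For $n=4$, these two facts still allow an interval of singular times. We show that covering these points loses less than any power of a logarithm, while a stopping time argument gains a fixed power.

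Section 2 states the precise theorem and four lemmas. Section 3 contains the barrier and the semiconcavity of $T$. Sections 4, 5 and 6 treat regular, collision and focusing points. Section 7 proves the theorem, and Section 8 discusses what remains open.

## 2. Preliminaries

### 2.1. Notation

We write $p:=u^{m-1}$ and $q:=m/(m-1)$, so that $u^m=p^q$ and $u=p^{q-1}$. Given a unit vector $e$, we set $\zeta_e:=\zeta\cdot e$ and $\zeta':=\zeta-\zeta_ee$. Dimension always means Hausdorff dimension. The equation is invariant under the scalings

$$p(x,t)\mapsto(\ell/r)\,p(y+rx,s+\ell rt),\qquad r,\ell>0.\tag{2.1}$$

### 2.2. Known results

**(K1)** The solution of (1.1) is bounded for $t\ge\tau>0$, continuous for $t>0$, and smooth where it is positive. It vanishes on each compact subset of $\Omega$ for a positive time, and it is eventually positive on each compact set [22, Chapters 9 and 14].

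**(K2)** Bounded positive solutions in $\mathbb R^n\times(0,\infty)$ satisfy $\partial_tp\ge|Dp|^2-p/t$, by the Aronson–Bénilan estimate [2]. Differentiate $tp$ along a segment parametrized linearly in $\log t$, and approximate $u$ by positive solutions. This gives, for the solution of (1.1),

$$p(x,t)\le2p(y,s)+\frac{|x-y|^2}{s-t},\qquad0<t<s\le2t.\tag{2.2}$$

**(K3)** Bounded non-negative weak solutions in $B_1\times(-1,0]$ are Hölder continuous in $B_{1/2}\times(-1/2,0]$. The exponent and the norm are controlled by $n$, $m$ and $\sup u$ [13]; see [9] for the pressure equation in non-divergence form.

**(K4)** Non-negative solutions of $\partial_t\xi=a(x,t)\Delta\xi$ satisfy the parabolic Harnack inequality, with a constant depending on $a$ only through its positive lower and upper bounds [18].

**(K5)** For each $\zeta\ne0$ there are $\delta_0,c_0>0$ with the following property [16, Theorem 1]. Suppose a continuous weak solution in $B_1\times(-1,0]$ satisfies

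$$(t+\zeta\cdot x-\delta_0)_+\le q|\zeta|^2p\le(t+\zeta\cdot x+\delta_0)_+.$$

Then, in the positivity set within $B_{c_0}\times(-c_0,0]$, $p$ is smooth up to the free boundary and $\partial_tp,|Dp|\ge c_0$. Each derivative of $p$ is bounded in terms of its order, $n$, $m$ and $\zeta$.

### 2.3. The potential and the linearized equation

A *local solution* in $B\times(-\infty,\bar t\,]$, where $B$ is a ball, is a bounded continuous weak solution $u\ge0$ which vanishes for very negative times and satisfies

$$p(x,t)\le2p(x,s)\quad\text{for }t\le s.\tag{2.3}$$

Its arrival time is $T(x):=\sup\{t:u(x,t)=0\}$. Its potential $w:=\int_{-\infty}^tu^m$ satisfies

$$w_t=u^m,\qquad\Delta w=u,\qquad\{w>0\}=\{u>0\}.$$

By (K3) and the Schauder estimates, $Dw$ and $D^2w$ are continuous. They vanish on $\{u=0\}$, where $w$ is minimal and $\Delta w=0$. In $\{u>0\}$ we define

$$f:=\frac{Dw}{w_t},\qquad\mathcal L:=\partial_t-mp\,\Delta.$$

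Statements about $f$ always refer to points of $\{u>0\}$. The scaling (2.1) divides $f$ by $\ell$. Since $w_t=(\Delta w)^m$,

$$\mathcal Lw_t=0,\qquad\mathcal L\,Dw=0,\qquad\mathcal Lw=(1-m)w_t.\tag{2.4}$$

A *subsolution* is a continuous function $\xi$ such that $\{\xi>0\}\subset\{u>0\}$, and $\xi$ is smooth with $\mathcal L\xi\le0$ in $\{\xi>0\}$. The usual maximum principle compares it with any non-negative barrier $\Xi$ satisfying $\mathcal L\Xi\ge0$ in $\{u>0\}$.

Suppose that $f_e$ never vanishes. Then its sign is constant on each component of $\{u>0\}$, and hence on each vertical line. The restrictions $u^\pm$ of $u$ to $\{\pm f_e>0\}$, extended by zero, are again local solutions. Indeed, their potentials satisfy $\Delta w^\pm=u^\pm$, because $Dw$ and $D^2w$ vanish on $\{u=0\}$.

### 2.4. Main result and overview of the strategy

**Definition 2.1.** A point $x\in\Sigma$ is a *collision point* if there are a unit vector $e$ and numbers $r,a_+,a_->0$ with the following property. In each of the cones

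$$\{y\in B_r(x):\pm(y-x)_e>|y-x|/2\},$$

$T$ is smooth with bounded derivatives of every order, and $DT(y)\to\mp a_\pm e$ as $y\to x$. We denote the set of collision points by $\Sigma_c$. The points of $\Sigma_f:=\Sigma\setminus\Sigma_c$ are called *focusing points*.

**Theorem 2.2.** *Let $u$ solve (1.1). Then $\dim T(\Sigma_c)=0$ and $\dim\Sigma_f\le n-2$. Moreover:*

1. *If $n=2$, then $\dim T(\Sigma)=0$.*
2. *If $n=3$, then $\mathcal H^{1/2}(T(\Sigma))=0$.*
3. *If $n\ge4$, then $\mathcal H^{n-4}(\Sigma\cap\{T=t\})=0$ for almost every $t$.*

Since $\mathcal H^0$ is the counting measure, this contains Theorem 1.1. The first step is a one-sided second order bound.

**Lemma 2.3 (Semiconcavity).** *Each point of $\Omega$ is the center of a ball $\mathcal B\subset\Omega$ for which there are $A\ge1$ and $\bar t\in(\sup_{\mathcal B}T,\,2\inf_{\mathcal B}T)$ with the following properties. For $x,y\in\mathcal B$ and $T(x)<t\le\bar t$,*

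$$|f(x,t)|\le A,\qquad T(y)\le t+f(x,t)\cdot(x-y)+A|x-y|^2.\tag{2.5}$$

*In $\mathcal B$, the function $T$ is $A$-Lipschitz and $T-A|x|^2$ is concave. If $f$ takes values in a closed convex set $\mathcal K$ near $(x,T(x))$, then $-DT\in\mathcal K$ almost everywhere near $x$.*

The theorem is local, so we fix one such ball. By (2.2), the extension of $u$ by zero is a local solution in $\mathcal B\times(-\infty,\bar t\,]$, and

$$p(x,t)\le\frac{|x-y|^2}{T(y)-t}\qquad\text{for }x,y\in\mathcal B,\ t<T(y).\tag{2.6}$$

We call $x\in\mathcal B$ *critical* if $T(y)\le T(x)+A|y-x|^2$ for all $y\in\mathcal B$.

**Lemma 2.4 (Regular points).** *A point of $\mathcal B$ is singular if and only if it is critical. In particular,*

$$|T(x)-T(y)|\le A|x-y|^2\qquad\text{for }x,y\in\Sigma\cap\mathcal B.\tag{2.7}$$

**Lemma 2.5 (Collision times).** $\dim T(\Sigma_c)=0$.

The last lemma gives two alternatives for $F:=\Sigma_f\cap\frac12\mathcal B$ at each scale. It is essential that $C_n$ does not depend on $K$.

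**Lemma 2.6 (Geometry of the focusing set).** *There is a dimensional constant $C_n$ with the following property. For every $K\ge2$ there are $\epsilon,r_0\in(0,1)$ such that every $S\subset F$ of diameter less than $r\le r_0$ satisfies one of the following.*

*(a) For some orthogonal projection $\pi$ onto an $(n-2)$-plane,*

$$|x-y|\le|\pi x-\pi y|+2r^{1+\epsilon}\qquad\text{for }x,y\in S.$$

*(b) $S$ is the union of at most $C_n$ sets $S_i$, each with such a projection $\pi_i$, and*

$$|x-y|\le2|\pi_ix-\pi_iy|+r^K\qquad\text{for }x,y\in S_i.$$

## 3. Localization and semiconcavity

### 3.1. The region of low pressure

The next lemma bounds the influence of lateral data by a multiple of $u^m$. It therefore remains effective at the free boundary.

**Lemma 3.1 (Localization).** *Let $u\ge0$ be a continuous weak solution in $B_R(y)\times[t_1,t_1+\tau]$ with $p\le P$, and set $\kappa:=P\tau/R^2$. Let $M\ge0$, and let $\xi\le M$ be a subsolution with $\xi(\cdot,t_1)\le0$. Then*

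$$\xi(y,t)\le MP^{-q}E(\kappa)\,u^m(y,t),\qquad E(\kappa):=C\kappa^qe^{-c/\sqrt\kappa},$$

*where $C,c>0$ depend only on $n$ and $m$.*

*Proof.* Let $k\ge q$ and $\eta:=(|x-y|/R)^{2k}$. Then $mp\Delta\eta\le C_1k^2pR^{-2}\eta^{1-1/k}$. By Young's inequality and $(p/P)^k\le P^{-q}u^m$,

$$\tau\,mp\Delta\eta\le\eta+(C_1k^2\kappa)^kP^{-q}u^m.$$

Since $\mathcal Lu^m=0$, the function

$$\Xi:=Me^{(t-t_1)/\tau}\big(\eta+(C_1k^2\kappa)^kP^{-q}u^m\big)$$

satisfies $\mathcal L\Xi\ge0$. It dominates $\xi$ on the parabolic boundary, and hence at $(y,t)$. Choose $k=\max\{q,(eC_1\kappa)^{-1/2}\}$. ∎

Fix $\kappa_0>0$ with $E(\kappa_0)\le1/2$.

**Corollary 3.2.** *In the setting of Lemma 3.1, the following hold for $t\in[t_1,t_1+\tau]$.*

*(a) If $\kappa\le\kappa_0$, then $u^m(y,t)\le2\sup_{B_R(y)}u^m(\cdot,t_1)$.*

*(b) Suppose that $u$ is a local solution with $|f|\le A$, and that $f(\cdot,t_1)$ takes values in a compact convex set $\mathcal K\subset\overline B_A$. Then $\operatorname{dist}(f(y,t),\mathcal K)\le2AE(\kappa)$.*

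*Proof.* For (a), take $\xi=u^m-\sup u^m(\cdot,t_1)$. For (b), take $\xi=\nu\cdot Dw-(\max_{\zeta\in\mathcal K}\nu\cdot\zeta)\,w_t$ for each unit vector $\nu$. ∎

### 3.2. Proof of Lemma 2.3

Center the coordinates at the given point, and let $w=\int_0^tu^m$. By (K1), there are positive $R,t_0,t_1,s_0$ such that $u=0$ in $B_{4R}\times(0,t_0]$ and $w(\cdot,t_1)\ge s_0$ in $B_R$.

Let $u_j$ be the solution with datum $u(\cdot,t_0/2)+1/j$ at time $t_0/2$. For $t\ge t_0$, these solutions are positive, smooth and, by (K3), locally uniformly Hölder continuous. They converge to $u$ locally uniformly, and smoothly in $\{u>0\}$. Let $\Delta h_j=u_j(\cdot,t_0)$ in $B_{3R}$ with zero boundary data, and put

$$w_j:=h_j+\int_{t_0}^tu_j^m.$$

Then $\Delta w_j=u_j$ and $h_j\to0$ in $C^2(\overline B_{2R})$. Also $|Dw_j|+|D^2w_j|\le C$ in $B_{2R}\times[t_0,t_1]$.

Let $V=(v,s)\in\mathbb R^{n+1}$ be a unit vector. By (K2),

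$$\begin{aligned}\partial_{VV}w_j&\ge\partial_{vv}w_j+qu_j\big(s^2|Dp_j|^2-2|s||Dp_j|\big)-Cu_j^m\\&\ge\partial_{vv}w_j-qu_j-Cu_j^m.\end{aligned}$$

Thus $\partial_{VV}w_j\ge-C$ in $B_{2R}\times[t_0,t_1]$, and $\partial_{VV}w_j\ge-o(1)$ at time $t_0$. For the operator $\mathcal L_j$ associated with $u_j$,

$$\mathcal L_j\partial_{VV}w_j=m(m-1)u_j^{m-2}(\partial_Vu_j)^2\ge0.$$

Apply Lemma 3.1 to $-\partial_{VV}w_j-o(1)$ and to $\pm\partial_iw_j-o(1)$. In the limit,

$$|Dw|\le Cw_t,\qquad\partial_{VV}w\ge-Cw_t\qquad\text{in }\{u>0\}\cap\big(B_R\times(0,t_1]\big).$$

For $0<s<s_0$, the equation $w(x,T_s(x))=s$ defines a smooth function $T_s$ in $B_R$, and $T_s\downarrow T$ as $s\downarrow0$. Differentiation gives

$$DT_s=-f(x,T_s(x)),\qquad\partial_{vv}T_s=-\frac{\partial_{VV}w}{w_t},\quad\text{where now }V=(v,\partial_vT_s).$$

Hence $|DT_s|\le A$ and $D^2T_s\le2AI$, with $A$ independent of $s$.

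Choose $\bar t\in(T(0),2T(0))$ with $w(0,\bar t)<s_0$, and then choose $\mathcal B$ small. Taylor's inequality for $T_s\ge T$, with $s=w(x,t)$, gives (2.5). The other assertions follow by letting $s\to0$. ∎

## 4. Regular points

### 4.1. Non-degeneracy and flatness

**Lemma 4.1.** *Let $u$ be a local solution and $d:=t-T(x)>0$. If $|f|\le N$ in $B_{d/(4N)}(x)\times(-\infty,t]$, then $p(x,t)\ge cd/N^2$, with $c=c(n,m)>0$.*

*Proof.* In this cylinder, $w(x_1,t_1)\le w(x_2,t_2)$ whenever $t_2-t_1\ge N|x_1-x_2|$. So $u$ vanishes on the ball at time $T(x)-d/4$, whereas $u(x,T(x)+d/4)>0$. By Corollary 3.2(a), $p(x_1,t_1)\ge cd/N^2$ at some point of the cylinder with $t_1\le T(x)+d/4$. Using (2.3) twice,

$$\frac d2\Big(\frac{cd}{2N^2}\Big)^q\le w(x_1,t-d/4)\le w(x,t)\le d\,(2p(x,t))^q.\qquad∎$$

**Lemma 4.2.** *Given $\zeta\ne0$ and $N>0$, there are $\epsilon,c>0$ such that the following holds. Let $u$ be a local solution in $B_1\times(-\infty,0]$ with $p\le N$, $|f-\zeta|\le\epsilon$, and the origin on its free boundary. Then the conclusions of (K5) hold with $c$ in place of $c_0$.*

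*Proof.* Consider a sequence of such solutions $u_j$ with $\epsilon_j\to0$. The potential $w_j$ is non-decreasing in every direction $(v,s)$ with $s+\zeta\cdot v\ge\epsilon_j|v|$. Therefore $u_j=0$ where $t+\zeta\cdot x\le-\epsilon_j$, and $u_j>0$ where $t+\zeta\cdot x>\epsilon_j$.

By (K3), a subsequence converges uniformly in $B_{1/2}\times(-\infty,0]$. The limit satisfies $Dw=\zeta w_t$, so its pressure is a function of $z=t+\zeta\cdot x$. It vanishes for $z\le0$, and by Lemma 4.1 it is positive for small $z>0$. It solves $|\zeta|^2\frac{d}{dz}p^q=p^{q-1}$, so $p=z_+/(q|\zeta|^2)$.

The uniform convergence and the location of the supports show that (K5) applies to $u_j$ for large $j$, after a dilation. ∎

### 4.2. A Harnack inequality for $f$

We return to our solution. All cylinders are understood to lie in $\mathcal B\times(-\infty,\bar t\,]$.

**Lemma 4.3.** *Given $N\ge1$ there is $\lambda\in(0,1/N)$, and given also $\epsilon\in(0,1)$ there is $c=c(n,m,N,\epsilon)\in(0,1)$, such that the following holds. Suppose that $\ell\ge Ar$ and*

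$$|DT|\le N\ell,\qquad\partial_eT\le-\ell/N\qquad\text{a.e. in }B_r(y).$$

*Let $g=h-\nu\cdot f$, with $h$ and $\nu$ constant, be non-negative in $B_r(y)\times(-\infty,T(y)+\ell r/N]$. Let $X_i=(x_i,t_i)\in\{u>0\}$, $i=1,2$, satisfy*

$$|x_i-y|\le\lambda r,\qquad|t_i-T(y)|\le\lambda\ell r,\qquad\min\{t_2-t_1,\ t_1-T(x_1)\}\ge\epsilon\lambda\ell r.$$

*Then $g(X_2)\ge c\,g(X_1)$.*

*Proof.* By (2.1) we may assume $y=0$, $T(0)=0$ and $r=\ell=1$. Then (2.6) is unchanged, and the second inequality of (2.5) holds with $1$ in place of $A$. Testing the latter at the point $x+f/(2|f|)$ gives $|f|\le5N$ for $|x|<1/2$ and $t\le1/N$.

Write $d=t-T(x)$. Lemma 4.1, and (2.6) at the point $x-2Nde$, give

$$cd\le p\le4N^2d\qquad\text{where }d>0\text{ and }|x|,|t|\le(20N^2)^{-1}.\tag{4.1}$$

Let $\xi:=gw_t$, so that $\mathcal L\xi=0$. We may assume $g(X_1)>0$. Let $\eta\in(0,\epsilon\lambda)$ and $\mathcal R:=B_{2\lambda}\times[t_1+\epsilon\lambda/2,t_2]$.

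Suppose $X\in\mathcal R$ has $d\ge\eta$. Join $X_1$ to $X$ by a segment in the bi-Lipschitz coordinates $(x',d,t)$. For $\lambda=\lambda(N)$ small, this curve stays well inside the region of (4.1). It has bounded speed, and $d\ge\eta$ along it. A chain of Harnack inequalities (K4) gives $\xi(X)\ge c_\eta\,g(X_1)$.

After decreasing $c_\eta$, the function

$$\psi:=\Big(t-t_1-\frac{3\epsilon\lambda}4\Big)w_t+\frac{w}{m-1}-\frac{\xi}{c_\eta\,g(X_1)}$$

is therefore non-positive in $\mathcal R\cap\{d\ge\eta\}$. By (2.4), $\mathcal L\psi=0$. By (2.3), $w\le2^qd\,w_t$. So for $\eta$ small, $\psi\le0$ on the bottom of $\mathcal R$. By (4.1), $\psi\le C\eta^q$ in all of $\mathcal R$.

Lemma 3.1 in $B_\lambda(x_2)$ now gives $\psi(X_2)\le C\eta^qw_t(X_2)$, with $C$ independent of $\eta$. Fix $\eta$ so that $C\eta^q\le\epsilon\lambda/8$. Then $g(X_2)\ge c_\eta\,g(X_1)\,\epsilon\lambda/8$. ∎

### 4.3. Proof of Lemma 2.4

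A regular point is not critical, since $DT\ne0$ there. Conversely, suppose that $0$ is not critical, and translate time so that $T(0)=0$. By (2.5), every limit of $f$ at the origin lies in the closed convex set

$$\{\zeta:T(y)\le-\zeta\cdot y+A|y|^2\text{ for all }y\in\mathcal B\}.$$

This set does not contain zero. Hence $f_e\ge1/N$ and $|f|\le N$ near the origin, for some $e$ and $N$. So Lemma 4.3 applies in small balls $B_r$, with $\ell=1$.

Let $\mathcal K(r)$ be the closed convex hull of the values of $f$ in $B_r\times(-\infty,r/N]$. Take $X_1=(\lambda re,-\lambda r/(2N))$, $\epsilon=1/(4N)$ and $h=\max_{\zeta\in\mathcal K(r)}\nu\cdot\zeta$. Since $\nu$ is arbitrary,

$$\mathcal K\big(\lambda r/(4N^2)\big)\subset(1-c)\,\mathcal K(r)+c\,f(X_1).$$

Thus $f$ has a limit $\zeta\ne0$ at the origin.

Let $y=-\eta re$ with $0<\eta\le1/(2N^2)$, so that $0<T(y)\le N\eta r$. By (2.6) at the point $-re$, we have $p\le Cr$ in $B_r(y)\times(-\infty,T(y)]$. For small $r$, Lemma 4.2 applies to this cylinder after scaling. For small $\eta$, the resulting cylinder of smoothness contains a neighborhood of the origin. ∎

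## 5. Collisions

In this section and the next we fix a critical point in $\frac12\mathcal B$. We translate it to the origin and arrange that $T(0)=0$. Constants may depend on $u$, $\mathcal B$ and $A$, but not on the point unless stated otherwise. For small $\rho$, define

$$Q_\rho:=B_\rho\times(-\infty,2A\rho^2],\qquad P(\rho):=\sup_{Q_\rho}p,\qquad Z(\rho,L):=B_\rho\times(-\infty,-\rho/L].$$

The Lipschitz bound and criticality give

$$u=0\ \text{ in }B_\rho\times(-\infty,-A\rho],\qquad u>0\ \text{ in }B_\rho\times\{2A\rho^2\}.\tag{5.1}$$

We only use pairs $(\rho,L)$ with $A\rho L\le1/2$. Then $Q_\rho\setminus Z(\rho,L)$ has height at most $2\rho/L$, and (2.5) with $y=0$ gives

$$f\cdot x>0\quad\text{and}\quad|f|\ge\frac1{2L}\qquad\text{in }Z(\rho,L).\tag{5.2}$$

Finally, for some $\alpha\in(0,1)$ and all small $\rho$,

$$P(\rho)\le\rho^\alpha,\qquad\sup_{Q_\rho}|Dw|\le C\rho\,P(2\rho)^{q-1}.\tag{5.3}$$

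The first bound follows from (K3). The second follows from the elliptic Harnack and gradient estimates for $\Delta w=u$, since $w\ge0$ and $w(0,t)\le2A\rho^2P(\rho)^q$ in $Q_\rho$.

The main result of this section says that a nearly one-dimensional configuration at a single scale forces a collision.

**Proposition 5.1.** *Given $\beta\in(0,1/4)$, the following holds for all large $\Lambda$. Suppose that, for some $\bar\rho\le\Lambda^{-3}$ and some unit vector $e$,*

$$P(\bar\rho)\le\Lambda^{1-2\beta}\bar\rho,\qquad|f'|\le\Lambda^{-2\beta}|f_e|+\Lambda^{-1-3\beta}\ \text{ in }Q_{\bar\rho}.\tag{5.4}$$

*Then the origin is a collision point.*

### 5.1. Separating the fronts

**Lemma 5.2.** *Let $0<\theta\le1/10$. Suppose that $|f'|\le\theta|f_e|$ in $Z(\rho,L)$ and $2P(\rho)\le\kappa_0\theta^2L\rho$. Then*

$$\pm f_e>0\ \text{ in }Z(\rho,L)\cap\{\pm x_e>\theta\rho\},\qquad T<-\rho/L\ \text{ in }B_{\rho/2}\cap\{|x_e|\ge4\theta\rho\}.$$

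*Proof.* The first assertion follows from $f\cdot x>0$. For the second, let $y\in B_{\rho/2}$ with $y_e\ge4\theta\rho$. By (5.1) and Corollary 3.2(a), $w(\cdot,-\rho/L)$ is positive at some point of $B_{\theta\rho}(y-2\theta\rho e)$. By the first assertion, it is non-decreasing along the segment from that point to $y$. The other side is symmetric. ∎

Assume (5.4), and set

$$L_0:=\Lambda^{1+\beta},\qquad\mu:=\tfrac1{16}\Lambda^{\beta-1},\qquad\theta:=\Lambda^{-\beta/4},$$

$$\delta:=(\log\Lambda)^{-2},\qquad\sigma:=e^{-(\log\Lambda)^6},\qquad\omega(L):=e^{-L^{\beta/8}}.$$

We will contract the range of $f$ on each side by a factor $1-\sigma$, with errors $\omega(L)$ much smaller than $\sigma$. Define

$$\mathcal C^\pm:=\{\zeta:\pm\zeta_e\ge\mu,\ |\zeta'|\le\theta|\zeta_e|\}.$$

A pair $(\rho,L)$ with $\rho\le\bar\rho$ is *admissible* if

$$L\ge L_0,\qquad\rho L\le\Lambda^{-1},\qquad P(\rho)\le\Lambda\rho,\qquad f\in\mathcal C^+\cup\mathcal C^-\text{ in }Z(\rho,L).$$

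Let $Z^\pm(\rho,L)$ be the part of $Z(\rho,L)$ where $\pm f_e>0$. Let $\mathcal K^\pm(\rho,L)$ be the closed convex hull of $f(Z^\pm(\rho,L))$.

Lemma 5.2 applies to every admissible pair. So both hulls are non-empty, and

$$-DT\in\mathcal C^\pm\qquad\text{a.e. in }B_{\rho/2}\cap\{\pm x_e>4\theta\rho\}.\tag{5.5}$$

Put $\ell_\pm(s):=-T(\pm se)/s$. By semiconcavity, $\ell_\pm(s)+As$ is non-decreasing. By (5.5),

$$\mu/2\le\ell_\pm(s)\le A\qquad\text{for }\delta\rho\le s\le\rho/4.\tag{5.6}$$

Note that $A\rho/\mu\to0$ and $\theta/\delta\to0$ as $\Lambda\to\infty$. We call $\rho$ *good* if $\ell_\pm(\rho/4)\le\frac{11}{10}\ell_\pm(\delta\rho)$ for both signs.

### 5.2. Improvement on each side

The pressure behind a front may be much larger than the speed of the front suggests. For this reason the next lemma needs more than a Harnack chain.

**Lemma 5.3.** *Let $(\rho,L)$ be admissible and $\rho$ good. There are $\zeta^*_\pm\in\mathcal K^\pm(\rho,L)$ such that*

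$$f\in(1-\sigma)\,\mathcal K^\pm(\rho,L)+\sigma\zeta^*_\pm\qquad\text{in }Z^\pm(\rho,L)\cap\{|x|<\rho/400\}.$$

*Proof.* We treat the plus sign and write $\ell:=\ell_+(\delta\rho)$. Let $|x'|\le\rho/4$ and $2\delta\rho\le x_e\le\rho/8$. By (5.5), $T(x)$ lies between the two values $T((x_e\pm\theta\rho)e)$. Since $\rho$ is good,

$$\tfrac34\ell x_e\le-T(x)\le\tfrac54\ell x_e.$$

By semiconcavity, we can compare $\partial_eT$ with its difference quotients over $[x_e/2,x_e]$ and $[x_e,2x_e]$. Together with (5.5), this yields

$$\partial_eT\le-\ell/5,\qquad|DT|\le5\ell\qquad\text{a.e. in }\{|x'|\le\rho/4,\ 4\delta\rho\le x_e\le\rho/16\}.\tag{5.7}$$

Take $\lambda$ from Lemma 4.3 with $N=5$, and set

$$r:=\delta\rho,\qquad d_0:=\lambda\ell r/400,\qquad x^*:=\rho e/32,\qquad X^*:=(x^*,T(x^*)+d_0).$$

For a unit vector $\nu$, let $g:=\max_{\zeta\in\mathcal K^+}\nu\cdot\zeta-\nu\cdot f$, which is non-negative in $Z^+$. Write $g^*:=g(X^*)$. It suffices to prove that $g\ge\sigma g^*$ in $Z^+\cap\{|x|<\rho/400\}$, and then take $\zeta^*_+=f(X^*)$.

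*Step 1: near the front.* Let $|x|\le\rho/64$ and $x_e\ge5\delta\rho$. The segment from $x^*$ to $x$ makes an angle of at most $\pi/6$ with $-e$. By (5.5) and (5.7), $T$ increases along it at a rate between $\ell/10$ and $5\ell$.

Divide the segment at points $x_k$ into at most $C/\delta$ pieces, with lengths in $[\lambda r/20,\lambda r/10]$. Since $T(x_k)+\ell r/5\le-3\ell\delta\rho\le-\rho/L$, Lemma 4.3 applies in each $B_r(x_k)$, with $\epsilon=1/400$. Passing through the points $(x_k,T(x_k)+d_0)$, we obtain

$$g(x,t)\ge e^{-C/\delta}g^*\qquad\text{for }0<t-T(x)\le d_0.\tag{5.8}$$

*Step 2: behind the front.* Let $|x|\le\rho/100$ and $x_e\ge6\delta\rho$. Set $r_1:=d_0/(20\ell)$, a fixed multiple of $\delta\rho$, and $t_1:=T(x)+d_0/2$. In $B_{r_1}(x)$ we have $t_1-T\in[d_0/4,d_0]$. So Lemma 4.1 gives $p(\cdot,t_1)\ge cd_0\ge\rho/\Lambda$ there. By (5.8),

$$gw_t\ge e^{-C/\delta}(\rho/\Lambda)^qg^*\qquad\text{in }B_{r_1}(x)\times\{t_1\}.$$

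By admissibility and (2.6), $p\le\bar p(t):=\min\{\Lambda\rho,\rho^2/|t|\}$ in $B_\rho$ for $t<0$. Moreover, $\int_{-A\rho}^0\bar p\le C\rho^2\log\Lambda$.

Let $\phi$ be the first Dirichlet eigenfunction of $B_{r_1}(x)$, with $\phi(x)=1$ and eigenvalue $c_nr_1^{-2}$. Then

$$\phi\,\exp\Big(-mc_nr_1^{-2}\int_{t_1}^t\bar p\Big)$$

is a subsolution. Compare a multiple of it with $gw_t$, and use $w_t\le(\Lambda\rho)^q$. Together with (5.8), this gives

$$g\ge e^{-C\delta^{-2}\log\Lambda}g^*\ge2\sigma g^*\qquad\text{in }Z^+\cap\{|x|\le\rho/100,\ x_e\ge6\delta\rho\}.\tag{5.9}$$

*Step 3: the remaining layer.* Let $\psi:=(2\sigma g^*-g)w_t$ in $Z^+$, and $\psi:=0$ in the rest of $Z(\rho,L)$. This is a subsolution for $u^+$, bounded above by $M:=2\sigma g^*(\Lambda\rho)^q$. It vanishes for $t\le-A\rho$. By (5.9) and Lemma 5.2, $\psi\le0$ where $|x|\le\rho/100$ and $|x_e|\ge6\delta\rho$.

Take coordinates with $e=e_n$, and let $k:=1/(6\delta\rho)$. For $y\in B_{\rho/200}$, compare $\psi$ with the harmonic function

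$$2M\cos(kx_n)\sum_{i<n}\frac{\cosh(k(x_i-y_i))}{\cosh(kc\rho)}$$

over the box $\{|x_n|<6\delta\rho,\ |x_i-y_i|<c\rho\text{ for }i<n\}\subset B_{\rho/100}$. We get $\psi\le CMe^{-c/\delta}$ over $B_{\rho/200}$.

Now apply Lemma 3.1 from time $-A\rho$, with $R=\rho/400$, $P=\Lambda\rho$ and $\kappa\le C\Lambda$. Over $B_{\rho/400}$,

$$\psi\le C\Lambda^qe^{-c/\delta}\sigma g^*w_t\le\sigma g^*w_t.$$

This is the required bound for $g$. ∎

**Lemma 5.4.** *Let $(\rho,L)$ be admissible, with hulls $\mathcal K^\pm$ of diameter at most $D$. Put $\omega:=\omega(L)$ and $\tilde\rho:=\rho/800$. Let $\tilde L\in[L,2L]$ satisfy either $\tilde L=L_0$ or $\tilde L(D+\omega)<1/16$. Then:*

1. *$P(\tilde\rho)\le\Lambda\tilde\rho$.*
2. *The convex hull of $\mathcal K^+\cup\mathcal K^-$ is within distance $\omega$ of zero.*
3. *$f_e\ne0$ in $Z(\tilde\rho,\tilde L)$, and $\mathcal K^\pm(\tilde\rho,\tilde L)\subset\mathcal K^\pm+\overline B_\omega$.*
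4. *If $\rho$ is good, then $\operatorname{diam}\mathcal K^\pm(\tilde\rho,\tilde L)\le(1-\sigma)D+2\omega$.*

*Proof.* We apply Corollary 3.2 from time $-\rho/L$, in balls of radius comparable to $\rho$. In each case $\kappa\le C\Lambda/L\le CL^{-\beta/2}$. Hence $\kappa\le\kappa_0$ and $2AE(\kappa)\le\omega$.

(1) In the part of $Z(\rho,L)$ over $B_{\rho/2}$, (5.3) gives

$$w_t\le|Dw|/\mu\le C\Lambda^{-\beta}(\Lambda\rho)^q.$$

By Corollary 3.2(a), twice this bound holds in $Q_{\rho/4}$. This proves (1) for large $\Lambda$.

(2) By Corollary 3.2(b), the values of $f$ in $Q_{\rho/2}$ lie in

$$\mathcal K:=\operatorname{conv}(\mathcal K^+\cup\mathcal K^-)+\overline B_\omega.$$

So $-DT\in\mathcal K$ near the origin. If $0\notin\mathcal K$, then $T$ grows linearly along some ray from the origin, which contradicts criticality.

(3) We first show that $f_e\ne0$ in $Z(2\tilde\rho,2\tilde L)$, where $|f|\ge1/(4\tilde L)$ by (5.2). If $\tilde L=L_0$, this follows from (5.4).

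Otherwise, choose $\zeta_\pm\in\mathcal K^\pm$. Every point of $\mathcal K$, including zero, is within $D+\omega$ of the segment $[\zeta_-,\zeta_+]$. So $f$ is within $2(D+\omega)$ of the line $\mathbb R(\zeta_+-\zeta_-)$, on which $|\zeta'|\le|\zeta_e|$. If $f_e=0$, then $|f|\le4(D+\omega)<1/(4\tilde L)$, a contradiction.

Thus $u^\pm$ are local solutions in $Z(2\tilde\rho,2\tilde L)$. Applying Corollary 3.2(b) to each of them proves (3).

(4) Repeat the last application with the smaller convex sets given by Lemma 5.3. ∎

### 5.3. Proof of Proposition 5.1

*Step 1: the first admissible pair.* By (5.2) and (5.4), we have $f_e\neq0$ and $|f'|\le\frac\theta2|f_e|$ in $Z(\bar\rho,2L_0)$. Also $|f_e|\ge4\mu$ in $Z(\bar\rho,\Lambda^{1-\beta})$.

Apply Corollary 3.2(b) to $u^\pm$ from time $-\bar\rho\Lambda^{\beta-1}$, with $\kappa\le4\Lambda^{-\beta}$. With $\rho_0:=\bar\rho/2$, we obtain

$$|f_e|\ge2\mu,\qquad|f'|\le\tfrac\theta2|f_e|\qquad\text{in }Z(\rho_0,L_0).\tag{5.10}$$

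In particular, $(\rho_0,L_0)$ is admissible.

*Step 2: iteration.* Define

$$\rho_j:=800^{-j}\rho_0,\qquad a_j:=4A(1-\sigma/2)^j,\qquad L_j:=\max\Big\{L_0,\frac1{40a_j}\Big\},\qquad\omega_j:=\omega(L_j).$$

For large $\Lambda$, we have $\omega(L)\le\Lambda^{-4}\sigma/(40L)$ for all $L\ge L_0$. Therefore

$$\omega_j\le\Lambda^{-4}\sigma a_j,\qquad\sum_{i\ge j}\omega_i\le2\Lambda^{-4}a_j.\tag{5.11}$$

Let $N_j$ be the number of radii among $\rho_0,\dots,\rho_{j-1}$ that are not good. If the corresponding pairs are admissible, then $N_j\le C(\log\Lambda)^2$. Indeed, at each such radius one of the monotone functions $\log(\ell_\pm(s)+As)$ increases by a fixed amount over $[\delta\rho_i,\rho_i/4]$. These intervals have overlap at most $C\log(1/\delta)$, and by (5.6) the total increase is at most $C\log\Lambda$. In particular, $(1+\sigma)^{N_j}\le2$.

We claim that $(\rho_j,L_j)$ is admissible and that its hulls satisfy

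$$\operatorname{diam}\mathcal K_j^\pm\le\tfrac12a_j(1+\sigma)^{N_j}\le a_j.\tag{5.12}$$

This holds for $j=0$. Suppose it holds up to $j$. Then either $L_{j+1}=L_0$ or $L_{j+1}(a_j+\omega_j)<1/16$, so Lemma 5.4 applies.

By (5.11), the accumulated errors are much smaller than $\theta\mu$. So (5.10) gives $\mathcal K^\pm_{j+1}\subset\mathcal C^\pm$, and the next pair is admissible.

The first bound in (5.12) is multiplied by at most $1-3\sigma/4$ if $\rho_j$ is good. Otherwise it is multiplied by at most $1+\sigma/4\le(1-\sigma/2)(1+\sigma)$. This proves the claim.

By (5.11) and (5.12), the hulls converge to points $\zeta_\pm\in\mathcal C^\pm$, and $\mathcal K_j^\pm\subset\overline B_{2a_j}(\zeta_\pm)$. By Lemma 5.4(2), $\zeta_+$ and $\zeta_-$ point in opposite directions.

For the rest of this proof, constants may depend on the point and on $\Lambda$. Since $a_j$ is a constant times a positive power of $\rho_j$, there is $\gamma\in(0,1)$ such that, for all small $\rho$,

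$$P(\rho)\le C\rho,\qquad\operatorname{dist}(f,\{\zeta_+,\zeta_-\})\le\rho^\gamma\ \text{ in }Z(\rho,\rho^{-\gamma}).\tag{5.13}$$

*Step 3: higher derivatives.* Replace $e$ by $\zeta_+/|\zeta_+|$. Given a small $y$ with $y_e>|y|/2$, define $\rho$ by $y_e=4\rho^{1+\gamma/3}$. By (5.13), Lemma 5.2 applies with $L=\rho^{-\gamma}$ and with $\rho^{\gamma/3}$ in place of $\theta$.

Hence $T(y)<-\rho^{1+\gamma}$, and $u=u^+$ near $(y,T(y))$. In particular, $y$ is not critical, so it is regular, and $|DT(y)+\zeta_+|\le\rho^\gamma$.

Apply Lemma 4.2 to $u^+$ in $B_{\rho/2}(y)\times(-\infty,T(y)]$, and differentiate the identity $p(x,T(x))=0$. For every $k\ge1$,

$$|D^kT(y)|\le C_k\rho^{1-k}\le C_k|y|^{-\chi k},\qquad\chi:=(1+\gamma/3)^{-1}<1.$$

Integrate in the direction $e$, starting at a fixed distance from the vertex. Since $|y+se|\ge(|y|+s)/2$ for $s\ge0$, each integration lowers both the order of the derivative and the singular exponent by one. So $D^jT$ is bounded in the cone near the origin whenever $j<(1-\chi)k-1$.

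As $k$ is arbitrary, all derivatives are bounded. The opposite cone is treated in the same way. ∎

### 5.4. Proof of Lemma 2.5

Fix $k\ge1$. At $x\in\Sigma_c$, let $P_x^\pm$ be the Taylor polynomials of degree $k$ of $T$ in the two cones. We can write $\Sigma_c$ as a countable union of sets $S$, each with a unit vector $e_0$ and a constant $M$, such that the following holds. For $x\in S$, the coefficients of $P^\pm_x$ are bounded by $M$, and

$$|T(y)-P_x^\pm(y)|\le M|y-x|^{k+1}\quad\text{if }|y-x|\le1/M\text{ and }\pm(y-x)\cdot e_0\ge\tfrac9{10}|y-x|.$$

Let $x,z\in S$ be at a small distance $s$. Their cones of the same sign both contain $B_s(x\pm10se_0)$. By equivalence of norms on polynomials,

$$|D^j(P_x^\pm-P_z^\pm)(x)|\le Cs^{k+1-j},\qquad0\le j\le k.$$

Whitney's extension theorem gives $T^\pm\in C^k(\mathbb R^n)$ with these jets on $S$.

The set $\mathcal M:=\{T^+=T^-,\ DT^+\ne DT^-\}$ is a $C^k$ hypersurface containing $S$. On $S$ the two gradients are parallel, so both are normal to $\mathcal M$. Thus $S$ consists of critical points of $T^+|_{\mathcal M}$.

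The critical values of a real $C^k$ function of $n-1$ variables have zero $\mathcal H^{(n-1)/k}$ measure [14, Theorem 3.4.3]. Hence $\mathcal H^{(n-1)/k}(T(\Sigma_c))=0$ for every $k$. ∎

## 6. Focusing points

Fix $K\ge2$. With $\alpha$ from (5.3), set

$$b:=\alpha/5,\qquad J:=\lceil2qK/b\rceil,\qquad\epsilon:=b/(5J).$$

We will prove Lemma 2.6 with $\epsilon/n$ in place of $\epsilon$. Throughout, $r$ is small depending on $K$.

Call $r$ *narrow* at a critical point $x$ if $\Sigma\cap B_r(x)$ lies within distance $r^{1+\epsilon/n}$ of an $(n-2)$-plane through $x$. Otherwise call it *wide*.

Suppose that $r$ is wide at the origin. Choose $y_1,\dots,y_{n-1}\in\Sigma\cap B_r$ successively, each at distance more than $r^{1+\epsilon/n}$ from the span of the previous ones. Put $v_i:=y_i/r$, and let $e$ be a unit normal to their span. The $v_i$ span a parallelepiped of $(n-1)$-volume at least $r^{(n-1)\epsilon/n}$. Therefore

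$$r^\epsilon|\zeta'|\le\max_i|\zeta\cdot v_i|\qquad\text{for all }\zeta\in\mathbb R^n.\tag{6.1}$$

Also, by (2.5) and (2.7), every $y\in\Sigma\cap\mathcal B$ satisfies

$$f\cdot y\le\rho|f|+7A\max\{\rho,|y|\}^2\qquad\text{in }Q_\rho.\tag{6.2}$$

### 6.1. Growth of the pressure below a wide scale

Inequality (6.2) bounds the tangential components of $f$ from one side only. This is enough to control the pressure over a long range of scales.

**Lemma 6.1.** *If $r$ is wide at the origin, then $P(s)\le r^{b-1}s$ for $s=r^{K+1}$.*

*Proof.* Let $R:=r^{1+b}$, so that $P(R)\le r^{4b-1}R$ by (5.3). Let $v:=-\sum_iv_i$. In $Q_R$, (6.2) gives $f\cdot v_i\le r^b|f|+7Ar$. Consequently

$$|f\cdot v_i|\le f\cdot v+n(r^b|f|+7Ar).$$

Together with (6.1), this gives

$$f\cdot v+r^{b/2}|f_e|\ge\tfrac12\big(r^\epsilon|f'|+r^{b/2}|f_e|\big)-Cr\qquad\text{in }Q_R.\tag{6.3}$$

**Claim.** *Let $r^{2b-1}\le\Lambda\le r^{b-1}$ and $r^{K+1}\le\rho\le R/2$. If $P(s)\le\Lambda s$ for $s\in[\rho,R]$, then $P(s)\le r^{-3\epsilon}\Lambda s$ for $s\in[r^{b/(2q)}\rho,R]$.*

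The hypothesis holds for $\Lambda=r^{2b-1}$ and $\rho=R/2$. At most $J$ applications of the claim reach the scale $r^{K+1}$. Since $3\epsilon J\le b$, the lemma follows.

To prove the claim, set

$$L:=r^{-\epsilon}\Lambda,\qquad\mu:=\frac{r^\epsilon}{16L},\qquad\psi:=\mu w_t-v\cdot Dw-r^{b/2}|\partial_ew|.$$

Note that $\mu\le r^{1-2b}$, and that $\mu/r\ge r^{2\epsilon-b}/16$ is large.

By (5.2) and (6.3), $\psi\le0$ in $Z(R,r^{3b-1})$. For the same reasons, for every $s\le R$ we have $\psi\le0$ at the points of $Z(s,2L)$ where $\partial_ew=0$. Elsewhere $\mathcal L\psi=0$. Hence $\psi-\eta w_t$ is a subsolution in $Z(s,2L)$ for every $\eta\ge0$.

Apply Lemma 3.1 from time $-Rr^{1-3b}$, with $\kappa\le4r^b$. It gives $\psi\le r^3w_t$ in $Z(R/2,L)$.

Next suppose that $\psi\le\eta w_t$ in $Z(s,L)$, with $s\in[\rho,R]$. The same lemma, with $\kappa\le4r^\epsilon$, gives $\psi\le(\eta+r^3)w_t$ in $Z(s/2,L)$. After at most $CK|\log r|$ steps, we find $\hat s\in[\rho,2\rho)$ with $\hat s\le R/2$ and $\psi\le\frac14\mu w_t$ in $Z(\hat s,L)$.

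The function

$$\tfrac34\mu w_t-v\cdot Dw-r^{b/2}\sup_{Q_{\hat s}}|Dw|$$

is therefore non-positive in $Z(\hat s,L)$, and it is a subsolution in all of $Q_{\hat s}$. One more application of Lemma 3.1, together with (5.3), gives

$$\tfrac12\mu w_t\le n|Dw|+Cr^{b/2}\rho^q\Lambda^{q-1}\qquad\text{in }Q_{\rho/2}.$$

Using (5.3) again, for $r^{b/(2q)}\rho\le s\le\rho/2$ we obtain

$$P(s)^q\le Cr^{-2\epsilon}\Lambda\big(sP(2s)^{q-1}+s^q\Lambda^{q-1}\big).$$

Let $\tilde\Lambda:=r^{-3\epsilon}\Lambda$. If $P(2s)\le2\tilde\Lambda s$, this yields $P(s)^q\le Cr^\epsilon(\tilde\Lambda s)^q\le(\tilde\Lambda s)^q$. The bound $P(s)\le\tilde\Lambda s$ is clear for $s\in[\rho/2,R]$, so the claim follows by dyadic induction. ∎

### 6.2. Focusing points cannot be surrounded

Let $\mathcal V$ be the set of directions $y/|y|$, where $y\in\Sigma$ and $r^K\le|y|<r$.

**Lemma 6.2.** *Suppose that the origin is a focusing point and that $r$ is wide there. Then there is a unit vector $\nu\perp e$ such that $|v\cdot e|\le1/10$ and $v\cdot\nu\le1/10$ for all $v\in\mathcal V$.*

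*Proof.* Let $s:=r^{K+1}$. By (6.2) and $|f|\le A$,

$$f\cdot v\le8Ar\quad\text{in }Q_s,\qquad\text{for }v\in\mathcal V\cup\{v_1,\dots,v_{n-1}\}.\tag{6.4}$$

We first show that $|v\cdot e|\le r^{b/4}$ for $v\in\mathcal V$. Otherwise, the simplex with vertices $0,v_1,\dots,v_{n-1},v$ has volume, and hence inradius, at least $cr^{\epsilon+b/4}$. By (6.4), $T\ge-4Ars$ on its dilation by $s/2$.

So $u(\cdot,-4Ars)$ vanishes on a ball in $B_s$ of radius $cr^{\epsilon+b/4}s$. By Lemma 6.1, Corollary 3.2(a) applies up to time $2As^2$, with $\kappa\le Cr^{b/2-2\epsilon}\le\kappa_0$. Then $u$ still vanishes at the center of that ball at time $2As^2$, which contradicts (5.1).

Now suppose that no $\nu$ has the stated property. Wherever $f'\ne0$, we can then choose $v\in\mathcal V$ with $f'\cdot v\ge|f'|/10$. By (6.4),

$$|f'|\le10r^{b/4}|f_e|+80Ar\qquad\text{in }Q_s.$$

With Lemma 6.1, this gives (5.4) for $\bar\rho=s$, $\Lambda=r^{b/2-1}$ and $\beta=b/8$. Also $s\le\Lambda^{-3}$, because $K\ge2$. By Proposition 5.1 the origin is a collision point, a contradiction. ∎

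### 6.3. Proof of Lemma 2.6

If $r$ is narrow at some point of $S$, then (a) holds. Otherwise, Lemma 6.2 assigns an orthonormal pair $(e_x,\nu_x)$ to each $x\in S$. Divide $S$ into at most $C_n$ sets, on each of which $e_x$ and $\nu_x$ are within $1/10$ of a fixed orthonormal pair $(e_0,\nu_0)$.

Let $x,y$ belong to one of these sets, with $|x-y|\ge r^K$. Applying Lemma 6.2 at both points gives

$$|(x-y)\cdot e_0|\le|x-y|/5,\qquad|(x-y)\cdot\nu_0|\le|x-y|/5.$$

So (b) holds for the projection onto $\{e_0,\nu_0\}^\perp$. ∎

## 7. Proof of the main theorem

In this section $k:=n-2$. We use only (2.7) and Lemmas 2.5 and 2.6.

### 7.1. Covering with a small logarithmic loss

**Lemma 7.1.** *Let $\eta\in(0,1)$ and $\varphi(r):=r^k|\log r|^{-\eta}$. Then $F$ has finite covers by subsets of diameters less than $r_i$, with $\max_ir_i$ and $\sum_i\varphi(r_i)$ arbitrarily small.*

*Proof.* It suffices to find $\vartheta<1$ with the following property: for small $r$, every $S\subset F$ of diameter less than $r$ has such a cover with $r_i\le r/2$ and $\sum\varphi(r_i)\le\vartheta\varphi(r)$. The lemma then follows by iteration.

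In case (b) of Lemma 2.6, cover each $\pi_iS_i$ by cubes of side $r^K$. The parts of $S_i$ above these cubes have diameter less than $Cr^K$. For small $r$, the sum is at most $CK^{-\eta}\varphi(r)$, with $C$ dimensional. Fix $K$ so that $CK^{-\eta}\le1/2$. This also fixes $\epsilon$.

In case (a), put $h:=r^{1+\epsilon/2}$. If $k=0$, then $S$ has diameter less than $h$, and $\varphi(h)=(1+\epsilon/2)^{-\eta}\varphi(r)$.

If $k\ge1$, choose $\tau>0$ with $(1+\tau)^2<(1+\epsilon/2)^\eta$. Fix a finite cover of the unit cube of $\mathbb R^k$ by balls of diameter less than $1/2$ and total volume at most $1+\tau$. Place a scaled copy of this cover on each cube of a grid of side $h$ that meets $\pi S$.

The union of these cubes has diameter at most $(1+o(1))r$. By the isodiametric inequality, the diameters $d_i$ of the balls satisfy

$$\sum_id_i^k\le(1+\tau)(1+o(1))\,r^k.$$

The part of $S$ above the $i$-th ball has diameter less than

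$$r_i:=d_i+3r^{1+\epsilon}=(1+o(1))\,d_i\le h.$$

Hence $\sum\varphi(r_i)\le(1+\tau)^2(1+\epsilon/2)^{-\eta}\varphi(r)$ for small $r$. ∎

### 7.2. A logarithmic gain in time

Where singular points are dense, we can improve (2.7) by passing through a chain of them. This is a classical idea in borderline Morse–Sard theorems; see Pavlica and Zajíček [21] for the planar theorem for differences of convex functions. We need a version with a rate.

**Lemma 7.2.** *Let $k\ge1$, and let $S\subset F$ have diameter less than $r$, with $r$ small. Then $S$ has a finite cover by subsets $S_j$ of diameter at most $r_j\le Cr$ such that*

$$\sum_jr_j^{k-1}\big(\operatorname{osc}_{S_j}T\big)^{1/2}\le Cr^k|\log r|^{-1/(4k)}.$$

*Proof.* Apply Lemma 2.6 with $K=2$. After dividing $S$ into at most $C_n$ parts, we may assume that

$$|x-y|\le2|\pi x-\pi y|+2r^{1+\epsilon}\qquad\text{for }x,y\in S.\tag{7.1}$$

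Let

$$M:=\lceil|\log r|^{1/(2k)}\rceil,\qquad G:=\lfloor\epsilon|\log r|/\log M\rfloor.$$

Start from a half-open cube of side $2r$ containing $\pi S$. Divide each cube into $M^k$ equal children, for $G$ generations. All sides are at least $r^{1+\epsilon}$. By (7.1), the part of $S$ above a cube of side $s$ has diameter at most $Cs$, and we take this bound as its $r_j$.

We discard the cubes that miss $\pi S$, and we stop at a cube if all its children meet $\pi S$.

Above a stopped cube of side $s$, any two points of $S$ are joined by a chain of at most $CM$ points of $S$, with steps at most $Cs/M$. By (2.7), the oscillation of $T$ there is at most $Cs^2/M$. The stopped cubes are disjoint, so they contribute at most $CM^{-1/2}r^k$ to the sum.

Every cube at which we do not stop loses at least one child. So the cubes remaining in generation $G$ have total volume at most

$$(1-M^{-k})^G(2r)^k\le Cr^k\exp\big(-|\log r|^{1/4}\big).$$

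By (2.7), their contribution is at most a constant times this volume. ∎

### 7.3. Proof of Theorem 2.2

Countably many balls $\frac12\mathcal B$ cover $\Omega$, and Lemma 2.5 handles $\Sigma_c$. It remains to consider $F$.

Lemma 7.1 gives $\dim F\le k=n-2$. If $n=2$, then $\dim T(F)=0$, because $T$ is Lipschitz.

Let $k\ge1$. Apply Lemma 7.1 with $\eta=1/(4k)$, and then apply Lemma 7.2 to each set of the cover. We obtain a sequence of finite covers of $F$ by subsets $S_j$ of diameter at most $r_j$. With $h_j:=\operatorname{osc}_{S_j}T$, these covers satisfy

$$\max_jr_j\to0,\qquad\sum_jr_j^{k-1}h_j^{1/2}\to0.$$

For $n=3$, this says that $\mathcal H^{1/2}(T(F))=0$.

For $n\ge4$, let $I_j$ be a closed interval of length $h_j$ containing $T(S_j)$. Since $h_j\le Ar_j^2$,

$$\int_{\mathbb R}\sum_jr_j^{n-4}\,\mathbf 1_{I_j}(t)\,dt=\sum_jr_j^{k-2}h_j\le A^{1/2}\sum_jr_j^{k-1}h_j^{1/2}\longrightarrow0.$$

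Along a subsequence of covers, the integrand tends to zero for almost every $t$. The sets $S_j$ with $t\in I_j$ cover $F\cap\{T=t\}$. Hence $\mathcal H^{n-4}(F\cap\{T=t\})=0$ for these $t$. When $n=4$ the integrand is an integer, so the slice is empty. ∎

## 8. Conclusion and further directions

The singular points of the advancing free boundary are the critical points of a semiconcave arrival time. Collisions occur on a set of times of dimension zero, in every space dimension. The focusing points have codimension at least two, and their covers are efficient enough to make the quadratic estimate (2.7) decisive at the endpoint $n=4$.

We have not proved smoothness at almost every time for $n\ge5$. Within this scheme, one would need an exponent larger than two in (2.7) on most of the focusing set. We expect this to require information on the unstable modes of focusing solutions. It would also be interesting to know whether $\Sigma_f$ is countably $(n-2)$-rectifiable in every dimension.

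Finally, our theorem makes no assertion about the part of the free boundary that is still waiting on the initial support. The proof of Lemma 2.3 uses an empty neighborhood at a positive time, which is not available there.

## References

1. S. B. Angenent and D. G. Aronson. Non-axial self-similar hole filling for the porous medium equation. *J. Amer. Math. Soc.* 14 (2001), 737–782.
2. D. G. Aronson and P. Bénilan. Régularité des solutions de l'équation des milieux poreux dans $\mathbb R^N$. *C. R. Acad. Sci. Paris Sér. A-B* 288 (1979), A103–A105.
3. D. G. Aronson and J. Graveleau. A self-similar solution to the focusing problem for the porous medium equation. *European J. Appl. Math.* 4 (1993), 65–81.
4. L. A. Caffarelli. The regularity of free boundaries in higher dimensions. *Acta Math.* 139 (1977), 155–184.
5. L. A. Caffarelli. Some aspects of the one-phase Stefan problem. *Indiana Univ. Math. J.* 27 (1978), 73–77.
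6. L. A. Caffarelli and A. Friedman. Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium. *Indiana Univ. Math. J.* 29 (1980), 361–391.
7. L. A. Caffarelli, J. L. Vázquez and N. I. Wolanski. Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation. *Indiana Univ. Math. J.* 36 (1987), 373–401.
8. L. A. Caffarelli and N. I. Wolanski. $C^{1,\alpha}$ regularity of the free boundary for the $N$-dimensional porous media equation. *Comm. Pure Appl. Math.* 43 (1990), 885–902.
9. H. A. Chang-Lara and M. S. Santos. Hölder regularity for non-variational porous media type equations. arXiv:2108.00464.
10. G. Colombo. Generic regularity in time for solutions of the Stefan problem in 4+1 dimensions. Preprint; see also the account in [20, Section 1].
11. P. Daskalopoulos and R. Hamilton. Regularity of the free boundary for the porous medium equation. *J. Amer. Math. Soc.* 11 (1998), 899–965.
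12. D. De Silva and O. Savin. A short proof of boundary Harnack principle. *J. Differential Equations* 269 (2020), 2419–2429.
13. E. DiBenedetto and A. Friedman. Hölder estimates for nonlinear degenerate parabolic systems. *J. Reine Angew. Math.* 357 (1985), 1–22.
14. H. Federer. *Geometric Measure Theory.* Springer, 1969.
15. A. Figalli, X. Ros-Oton and J. Serra. The singular set in the Stefan problem. *J. Amer. Math. Soc.* 37 (2024), 305–389.
16. C. Kienzler, H. Koch and J. L. Vázquez. Flatness implies smoothness for solutions of the porous medium equation. *Calc. Var. Partial Differential Equations* 57 (2018), Paper 18.
17. H. Koch. *Non-Euclidean Singular Integrals and the Porous Medium Equation.* Habilitation thesis, Heidelberg, 1999.
18. N. V. Krylov and M. V. Safonov. A property of the solutions of parabolic equations with measurable coefficients. *Izv. Akad. Nauk SSSR Ser. Mat.* 44 (1980), 161–175.
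19. J. Liu, J. Wang and M. Zhou. Free boundary regularity for the porous medium equation. arXiv:2610.25740.
20. Z. Long. Zero-dimensional singular times for parabolic obstacle problems with time-dependent diffusion. arXiv:2612.18918.
21. D. Pavlica and L. Zajíček. Morse–Sard theorem for d.c. functions and mappings on $\mathbb R^2$. *Indiana Univ. Math. J.* 55 (2006), 1195–1207.
22. J. L. Vázquez. *The Porous Medium Equation: Mathematical Theory.* Oxford University Press, 2007.
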